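# Pointwise ergodic theorems for singular spherical averages on semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, and let $n=\dim G/K$. We prove that averages over Riemannian spheres satisfy the pointwise ergodic theorem in $L^p$ exactly when $p>n/(n-1)$. Nevo and Stein proved this in real rank one for $n\ge3$. We settle $SL_2(\mathbb R)$ and all groups of higher rank. For simple $G$ we also prove almost everywhere convergence of the averages over single double cosets $KgK$, as $g\to\infty$ without any restriction, for every $p>2$. This convergence holds in $L^2$ if and only if $G$ is not locally isomorphic to some $SL_d(\mathbb R)$.

## 1. Introduction

Let $K$ be a maximal compact subgroup of $G$, with Haar probability measure $m_K$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Give $G/K$ the Killing metric and the base point $o=eK$. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, of dimension $r$, and identify it with its dual. We use the following notation.

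- $\Sigma^+$ is the set of positive restricted roots, $m_\beta$ are their multiplicities, and $\rho=\frac12\sum m_\beta\beta$.
- $\alpha_1,\dots,\alpha_r$ are the simple roots and $\omega_1,\dots,\omega_r$ is the dual basis.
- $\mathfrak a^+$ is the closed positive chamber and $W$ is the Weyl group.

An *action* is an ergodic measure-preserving Borel action of $G$ on a standard probability space $X$. For a measure $m$ on $G$, put $\pi(m)f(x)=\int f(g^{-1}x)\,dm(g)$.

We study two families of singular measures. The first is
$$\sigma_H=m_K*\delta_{\exp H}*m_K\qquad(H\in\mathfrak a).$$
The second is $s_t$, the bi-$K$-invariant lift of normalized area on the sphere $S_t\subset G/K$ of radius $t$ about $o$. The two families coincide in rank one.

For $1\le p<\infty$, call a family $(m_\tau)$ **good in $L^p$** if, for every action and every $f\in L^p(X)$,
$$\Big\|\sup_{|\tau|\ge1}|\pi(m_\tau)f|\Big\|_p\le C\|f\|_p
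\quad\text{and}\quad
\lim_{|\tau|\to\infty}\pi(m_\tau)f(x)=\int_Xf\quad\text{for a.e. }x .$$

### Previous results

For actions of $\mathbb R^n$, spheres are good for $p>n/(n-1)$. This is due to Jones [J] for $n\ge3$ and Lacey [La] for $n=2$, following the maximal theorems of Stein and Bourgain. For semisimple groups, the best results known to me are these.

- Nevo [N1] and Nevo–Stein [NS] proved that spheres are good for $p>n/(n-1)$ when $r=1$ and $n\ge3$.
- Cowling and Nevo [CN] treated singular averages in regular directions on *complex* groups, where the spherical functions are elementary.
- Margulis, Nevo and Stein [MNS] proved that *ball* averages are good for all $p>1$ and all $G$. This fails for $p=1$ on $PSL_2(\mathbb R)$ [BB].
- Ionescu [I] proved the spherical maximal inequality on rank-one symmetric spaces themselves, including the hyperbolic plane. Recent work in that setting includes [CSWY, DP, LS]. Since $G$ is not amenable, such inequalities do not transfer directly to actions.

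See [N2] for a survey and [HR] for recent noncommutative versions. These works leave open the case of circles in $SL_2(\mathbb R)$, the sharp theorem for spheres in higher rank, and double cosets in real groups of higher rank.

### New results

**Theorem A.** *For every $G$ as above, $(s_t)$ is good in $L^p$ if and only if $p>n/(n-1)$.*

For $I\subset\{1,\dots,r\}$, let $\Sigma_I^+$ be the set of positive roots that do not vanish on $\mathfrak a_I=\operatorname{span}(\omega_i:i\in I)$. Put
$$d(I)=\min_{\nu\in\mathfrak a\setminus0}\ \sum_{\beta\in\Sigma_I^+,\ \beta(\nu)\ne0}m_\beta,\qquad q=\min_{I\neq\emptyset}\frac{d(I)}{|I|},\qquad p_G=1+\frac1q .$$

**Theorem B.** *Let $G$ be simple. The whole $r$-parameter family $(\sigma_H)_{H\in\mathfrak a^+}$ is good in $L^p$ for $p>p_G$. Moreover:*

1. *If $\mathfrak g\cong\mathfrak{sl}_{r+1}(\mathbb R)$, then $p_G=2$, and the family is not good for any $p\le2$.*
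2. *Otherwise $p_G\le2-\frac1{r+1}$, so the family is good in $L^2$.*
3. *For every $H_0\in\mathfrak a^+\setminus0$, regular or not, the ray $(\sigma_{tH_0})$ is good for $p>1+1/d(I)$, where $I=\{i:\alpha_i(H_0)>0\}$.*

Theorem B is a pointwise form of the Howe–Moore theorem for $K$-averages. I do not claim that $p_G$ is optimal for the higher-rank groups in (2).

Say that an action has a *spectral gap* if the spectrum of the Laplacian on $K$-invariant functions of mean zero avoids $0$. This is automatic for simple groups of rank at least two. For such actions, in all the ranges above, the proofs give $\delta>0$ with
$$\Big\|\sup_{|\tau|\ge1}e^{\delta|\tau|}\Big|\pi(m_\tau)f-\int_Xf\Big|\Big\|_p\le C\|f\|_p. \tag{1.1}$$

### Method

Faure [F] writes the geodesic flow of a hyperbolic surface as a universal damping factor times two half-waves $e^{\pm it\sqrt{\Delta-1/4}}$, which merge into a Jordan block at the threshold. He deduces that renormalized spherical means solve a wave equation up to a small error.

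This picture depends only on the spectral parameter, so it makes sense in any action. We develop it in all ranks in two forms: a system of $|W|$ damped half-waves for $\sigma_H$ (§3), and a wave equation for renormalized spheres (§4). Dispersion then gives summability in the frequency, and damping gives summability in the radius. For $SL_d(\mathbb R)$ the dispersion is exactly critical, and the missing gain comes from local smoothing for the planar wave equation. No theorem of [F] is used as an input.

The half-wave expansion goes back to Harish-Chandra. The first-order system, and energy estimates for it, come from Cherednik and Opdam [O]. Its rational analogue is analysed for fixed regular spectral parameter in [RJ, L], and other uniform bounds for spherical functions appear in [BMMP]. The use of local smoothing for circular maximal functions is due to Sogge and Mockenhaupt–Seeger–Sogge [MSS].

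## 2. Preliminaries

The positive constants $a,c,C,\kappa$ may change from line to line.

### 2.1. Spectral theory

The standard facts used here are in [H]. Write $x\in G/K$ in Iwasawa coordinates as $x=\mathsf n\exp(\mathsf A(x))\,o$. The spherical functions are
$$\varphi_\lambda(x)=\int_Ke^{(\lambda+\rho)(\mathsf A(kx))}\,dk .$$
On the $K$-invariant part of $L^2(X)$ there is a projection-valued measure $\mathsf E$, carried by the positive definite $\varphi_\lambda$, such that for all bi-$K$-invariant $m$,
$$\pi(m)=\int\widehat m(\lambda)\,d\mathsf E(\lambda),\qquad\widehat m(\lambda)=\int\varphi_\lambda\,dm .$$

Only positive definite $\varphi_\lambda$ are considered below. Choose Borel representatives $\lambda=\eta+i\nu$ with $\eta$ dominant. Then $\eta\in\operatorname{conv}(W\rho)$ and $\langle\eta,\nu\rangle=0$. The eigenvalue of $-\Delta$ is
$$\mu=|\rho|^2-|\eta|^2+|\nu|^2\ge0 .$$
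Put $N_\lambda=1+|\nu|\asymp(1+\mu)^{1/2}$ and $\mu_*=\min(1,\mu)$.

We use the following form of property (T). If $G$ is simple and $r\ge2$, there is $\vartheta<1$ such that $\eta\in\vartheta\operatorname{conv}(W\rho)$ whenever $\varphi_\lambda\not\equiv1$. This is Cowling's uniform integrability theorem [C] combined with [K, Theorem 8.48]. In that case
$$(\rho-\eta)(H)\ge\kappa|H|\qquad(H\in\mathfrak a^+).\tag{2.1}$$

In rank one, either $\eta=0$, or $\nu=0$ and $|\rho|-|\eta|\ge\mu/(2|\rho|)$. For general $G$, the eigenvalue $\mu$ is a sum over the simple factors. Let $H^{(i)}$ be the component of $H$ in a factor with the largest eigenvalue. It follows that
$$(\rho-\eta)(H)\ge\kappa\mu_*|H^{(i)}|\qquad(H\in\mathfrak a^+).\tag{2.2}$$

### 2.2. Reduction to continuous functions

By Varadarajan's compact model theorem, we may assume that $X$ is compact metric and the action is continuous. It then suffices to treat continuous $f$.

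Indeed, monotone convergence extends the maximal inequality to nonnegative lower semicontinuous functions. For Borel $f\in L^p$, the function $|f|$ has a lower semicontinuous majorant of nearly the same norm. Now approximate $f$ rapidly in $L^p$ by continuous functions. For almost every $x$, the averages of $f$ exist for all $|\tau|\ge1$ and are uniform limits of those of the approximants. Measurability, the maximal inequality, convergence and (1.1) all pass to $f$.

### 2.3. Frequency decomposition

Fix a smooth $\chi\ge0$ on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1]$. Let $\chi_j$ be the probability measure on $G$ with density proportional to $\chi(2^jd(o,go))$. For a large integer $M$, define
$$P_j=m_K-(m_K-\chi_j)^{*M},\qquad Q_0=P_0,\qquad Q_j=P_j-P_{j-1}\quad(j\ge1).$$
For continuous $f$ we have $\sum_j\pi(Q_j)f=\pi(m_K)f$ uniformly.

The densities of $P_j$ and $Q_j$ are $O(2^{jn})$ and are supported within distance $O(2^{-j})$ of $o$. Their right-invariant derivatives of order $k$ have $L^1$ norm $O(2^{jk})$. Also $\int Q_j=0$ for $j\ge1$.

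A positive definite spherical function satisfies $|1-\varphi_\lambda(\exp Y)|\le\mu|Y|^2/2$ for $Y\in\mathfrak p$. Thus $|1-\widehat\chi_j|\lesssim4^{-j}\mu$. Integration by parts gives $|\widehat\chi_j|\lesssim(4^{-j}\mu)^{-M}$. Therefore
$$|\widehat Q_j(\lambda)|\lesssim\mu_*^M\min(N_\lambda/2^j,\ 2^j/N_\lambda)^{2M}\qquad(j\ge1).\tag{2.3}$$
For $j=0$ the same bound holds without the factor $\mu_*^M$. Implied constants may depend on $M$, but exponents denoted by $a$ do not.

### 2.4. Geometry

Fix any $t_0>0$. We have $s_t=\int\sigma_{tY}\,p_t(Y)\,dY$, where $Y$ runs over the unit vectors of $\mathfrak a^+$ and the probability density $p_t$ is proportional to $\prod\sinh^{m_\beta}\beta(tY)$.

For $t\ge t_0$, the logarithmic $t$-derivative of this product lies between two positive constants. Its integral is $\gtrsim t^{1-r}e^{2|\rho|t}$, as one sees from a cap of radius $c/t$ about $\rho/|\rho|$. Hence
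$$\partial_t\log|S_t|\asymp1,\qquad|\partial_tp_t|\lesssim p_t,\qquad p_t(Y)\lesssim t^ae^{-2t(|\rho|-\rho(Y))}.\tag{2.4}$$

Since $d(ke^Ho,ke^{H'}o)=|H-H'|$, balls $B(y,\epsilon)\subset G/K$ satisfy
$$\sigma_H(B(y,\epsilon))\le\sigma_{H'}\big(B(y,\epsilon+|H-H'|)\big).$$
By (2.4), the analogous inequality for $s_t$ and $s_{t'}$ holds up to a constant when $|t-t'|\lesssim1$. Multiplying it by $|S_{t'}|$ and integrating over $t'\in[t,t+\epsilon]$ gives
$$s_t(B(y,\epsilon))\lesssim\epsilon^{n-1}/|S_t|\qquad(t\ge t_0,\ \epsilon\lesssim1).\tag{2.5}$$

### 2.5. Three bounds for suprema

**Lemma 1.** *Let $N=2^j$.*

*(a) Let $m_\tau$ be $\sigma_H$, or $s_t$ with $t\ge1$. If $\Omega$ is covered by $V$ sets of diameter $O(1/N)$, then*
$$\Big\|\sup_{\tau\in\Omega}|\pi(m_\tau*Q_j)f|\Big\|_1\lesssim V\|f\|_1.$$
*On $L^\infty$ the same operator has norm $O(1)$.*

*(b) Let $F$ be a smooth $L^2(X)$-valued function on a parallelepiped $P$ with edges $v_1,\dots,v_k$. Then*
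$$\Big\|\sup_P|F|\Big\|_2\lesssim\max_{S\subset\{1,\dots,k\}}\ \sup_{H\in P}\Big\|\Big(\prod_{i\in S}\partial_{v_i}\Big)F(H)\Big\|_2 .$$

*(c) Let $F(H)=\pi(\sigma_H*Q_j)f$, and let $\Omega^*$ be the $1/N$-neighbourhood of a bounded set $\Omega\subset\mathfrak a$. For every $\epsilon>0$,*
$$\Big\|\sup_\Omega|F|\Big\|_4^4\lesssim_\epsilon N^{r+\epsilon}\int_{\Omega^*}\|F(H)\|_4^4\,dH+N^{-1}|\Omega^*|\,\|f\|_4^4 .$$

*Proof.* (a) Let $\tau_0$ be a parameter in one of the covering sets. By §2.4, all the kernels for that set are dominated by $CN^nm_{\tau_0}(B(y,C/N))$. This function of $y$ has integral $O(1)$.

(b) Apply the one-dimensional Sobolev inequality in each variable.

(c) On a cube of side $\ell=cN^{-1-\epsilon/r}$, and for $k\ge r$, the supremum of $|F|^4$ is bounded by a constant times the average of $|F|^4+\ell^{4k}|\nabla^kF|^4$. Derivatives in $H$ can be moved onto $Q_j$, so $\|\nabla^kF(H)\|_4\lesssim N^k\|f\|_4$. Take $k$ large and sum over the cubes of a grid that meet $\Omega$. ∎

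## 3. Double cosets as damped half-waves

We use Opdam's theorem [O, §3], for the root system $2\Sigma$ with parameters $m_\beta/2$. There is a function $G_\lambda$, holomorphic on a tube around $\mathfrak a$ independent of $\lambda$, such that $G_\lambda(0)=1$ and, for all $\xi$,
$$\partial_\xi G_\lambda(H)+\sum_{\beta\in\Sigma^+}m_\beta\,\beta(\xi)\frac{G_\lambda(H)-G_\lambda(s_\beta H)}{1-e^{-2\beta(H)}}=(\lambda+\rho)(\xi)\,G_\lambda(H).$$
Here $s_\beta$ is the reflection in $\beta$. The average of $G_\lambda$ over $W$ is $\varphi_\lambda\circ\exp$.

Put $u_w(H)=G_\lambda(wH)$ and $u=(u_w)_{w\in W}$. Then $\varphi_\lambda(e^H)=|W|^{-1}\sum_wu_w(H)$, and
$$\partial_\xi u_w=(\lambda+\rho)(w\xi)\,u_w-\sum_{\beta\in\Sigma^+}m_\beta\,\beta(w\xi)\frac{u_w-u_{s_\beta w}}{1-e^{-2\beta(wH)}}.\tag{3.1}$$

For $H\in\mathfrak a^+$, $0<\tau<1$ and $L\ge1$, define
$$I_H(\tau)=\{i:\alpha_i(H)>\tau\},\qquad d_{\nu,L}(I)=\min_{w\in W}\sum_{\gamma\in\Sigma_I^+,\ |\langle\nu,w\gamma^\vee\rangle|\ge L}m_\gamma .$$

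**Proposition 2.** *There is $\epsilon_0>0$ such that, uniformly in $\lambda$, $H\in\mathfrak a^+$, $L\ge1$ and $Z\in\mathfrak a_{\mathbb C}$ with $|Z|\le\epsilon_0/N_\lambda$,*
$$|u(H+Z)|\lesssim(1+|H|)^a\,e^{-(\rho-\eta)(H)}\exp\Big(-\frac12\int_{1/L}^1d_{\nu,L}(I_H(\tau))\,\frac{d\tau}\tau\Big).$$

*Proof.* Define $H^\flat$ by $\alpha_i(H^\flat)=\min(1,\alpha_i(H))$.

*Step 1: dispersion between $0$ and $H^\flat+Z$.* Let $U(t)=u(t(H^\flat+Z))$ for $0<t\le1$, and let $\theta_w=\nu(wH^\flat)$. For bounded $b$ with $|\operatorname{Im}b|\le1$ we have $b/(1-e^{-2tb})=1/(2t)+O(1)$. So (3.1) gives
$$U_w'=i\theta_wU_w-\frac1{2t}\sum_\beta m_\beta(U_w-U_{s_\beta w})+O(|U|).$$
The energy $E=|U|^2$ tends to $|W|$ as $t\to0$. It never vanishes, because $U$ solves a linear system that is regular for $t>0$. It satisfies
$$E'=-\frac1{2t}\sum_{w,\beta}m_\beta|U_w-U_{s_\beta w}|^2+O(E).$$

Put
$$\theta_{w,\beta}=\theta_w-\theta_{s_\beta w}=\beta(wH^\flat)\langle\nu,\beta^\vee\rangle,\qquad\zeta_{w,\beta}=U_w\overline{U_{s_\beta w}}/E.$$
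In the formula for $E'$, keep only the pairs in $\mathcal A_t=\{(w,\beta):t|\theta_{w,\beta}|\ge1\}$. This set is invariant under $(w,\beta)\mapsto(s_\beta w,\beta)$. Expanding the squares gives
$$(\log E)'\le-\frac1t\min_w\sum_{\beta:(w,\beta)\in\mathcal A_t}m_\beta+\frac1t\sum_{(w,\beta)\in\mathcal A_t}m_\beta\operatorname{Re}\zeta_{w,\beta}+O(1).\tag{3.2}$$

Fix a pair and drop the subscripts. We have $|\zeta|\le1$ and $\zeta'=i\theta\zeta+O(1/t)$. If $|\theta|\ge1$, integration by parts gives
$$\int_{1/|\theta|}^1\zeta\,\frac{dt}t=\Big[\frac{\zeta}{i\theta t}\Big]_{1/|\theta|}^1+O\Big(\int_{1/|\theta|}^1\frac{dt}{|\theta|t^2}\Big)=O(1).$$
So the second term on the right of (3.2) has bounded integral over $(0,1]$.

Now let $1/L<t<1$ and $\tau=1/(Lt)$. If $\gamma\in\Sigma^+_{I_H(\tau)}$, then $\gamma(H^\flat)>\tau$. If also $|\langle\nu,w\gamma^\vee\rangle|\ge L$, then $(w,\pm w\gamma)\in\mathcal A_t$, with the sign that makes the root positive. Thus the minimum in (3.2) is at least $d_{\nu,L}(I_H(\tau))$. Integrating (3.2) gives
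$$|u(H^\flat+Z)|^2\lesssim\exp\Big(-\int_{1/L}^1d_{\nu,L}(I_H(\tau))\frac{d\tau}\tau\Big).$$

*Step 2: damping between $H^\flat+Z$ and $H+Z$.* Treat the indices $i$ with $\alpha_i(H)>1$ one at a time. For each, move in the direction $\omega_i$ for time $s\in[0,\alpha_i(H)-1]$.

Only roots with $\beta(w\omega_i)\ne0$ occur in (3.1) along this segment. For such a root, the real part of $\beta(w\,\cdot)$ has the sign of $\beta(w\omega_i)$ and modulus at least $s+\frac12$. So the factor $(1-e^{-2\beta(w\,\cdot)})^{-1}$ equals $\mathbf 1_{\beta(w\omega_i)>0}+O(e^{-2s})$. Moreover,
$$\rho(w\omega_i)-\sum_{\beta\in\Sigma^+,\ \beta(w\omega_i)>0}m_\beta\beta(w\omega_i)=-\frac12\sum_{\beta\in\Sigma^+}m_\beta|\beta(w\omega_i)|=-\rho(\omega_i).$$
The system therefore reads
$$\frac{du}{ds}=\big(D+T+O(e^{-2s})\big)u,\qquad D=\operatorname{diag}\big(\lambda(w\omega_i)-\rho(\omega_i)\big).$$

Here $T$ is a constant matrix independent of $\lambda$. It couples $w$ to $s_\beta w$ only when $\beta(w\omega_i)>0$, and in that case $\rho(s_\beta w\omega_i)<\rho(w\omega_i)$. So $T$ is strictly triangular for a suitable ordering of $W$, and the Duhamel series for $e^{s(D+T)}$ terminates. Since $\eta(w\omega_i)\le\eta(\omega_i)$,
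$$\|e^{s(D+T)}\|\lesssim(1+s)^{|W|}e^{-s(\rho-\eta)(\omega_i)}$$
uniformly in $\nu$.

The function $(1+s)^{|W|}e^{-2s}$ is integrable, so Gronwall's inequality gives the same bound for the perturbed system. Multiply these bounds over the segments and use Step 1. ∎

By Cauchy's estimates, derivatives of $u$ of order $k$ at $H$ obey the same bound multiplied by $N_\lambda^k$.

## 4. A wave equation for Riemannian spheres

**Proposition 3.** *For $t\ge1$,*
$$|\widehat s_t(\lambda)|+N_\lambda^{-1}|\partial_t\widehat s_t(\lambda)|\lesssim t^a\,e^{-\kappa\mu_*t}\,N_\lambda^{-(n-1)/2}.$$

*Proof.* Denote the left side by $\Phi(t)$, and write $N=N_\lambda$.

*Step 1: damping.* On the unit vectors of $\mathfrak a^+$, the function $|\rho|-\rho(Y)+|Y^{(i)}|$ has a positive minimum, because $\rho^{(i)}\ne0$. So Proposition 2 with $L=1$, together with (2.2) and (2.4), gives
$$\Phi(t)\lesssim t^ae^{-\kappa\mu_*t}.\tag{4.1}$$
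This suffices when $\mu\le1$. From now on $\mu\ge1$, so $\sqrt\mu\asymp N$.

*Step 2: the equation.* Let $J$ be the Jacobian of $\operatorname{Exp}:\mathfrak p\to G/K$. On $\mathfrak a$ it equals $\prod(\sinh\beta/\beta)^{m_\beta}$, so $1\le J(Y)\le e^{2|\rho||Y|}$. Also
$$\log J(Y)=\tfrac12\operatorname{tr}_{\mathfrak g}h(\operatorname{ad}Y),\qquad h(z)=\log\frac{\sinh z}z .$$
The function $h$ is holomorphic on $|\operatorname{Im}z|<\pi$, and $\operatorname{ad}Y$ is self-adjoint. Apply Cauchy's formula on a contour at distance one from an interval containing the spectrum. It shows that all derivatives of $\log J$ grow at most polynomially. The same is then true of $\mathcal V=J^{-1/2}\Delta_{\mathfrak p}J^{1/2}$.

On $K$-invariant functions, the radial parts of the Laplacians of $G/K$ and of $\mathfrak p$ differ by
$$\sum m_\beta\Big(\coth\beta-\frac1\beta\Big)\partial_\beta=\nabla\log J\cdot\nabla.$$
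Hence $\psi=J^{1/2}\,\varphi_\lambda\circ\operatorname{Exp}$ satisfies $(\Delta_{\mathfrak p}+\mu)\psi=\mathcal V\psi$.

Let $\mathbb S$ be the unit sphere of $\mathfrak p$, and put $\Psi(t,Y)=t^{(n-1)/2}\psi(tY)$ for $Y\in\mathbb S$. In polar coordinates,
$$\partial_t^2\Psi+\mu\Psi=\Big(\mathcal V(tY)+\frac{(n-1)(n-3)}{4t^2}-\frac{\Delta_{\mathbb S}}{t^2}\Big)\Psi.\tag{4.2}$$
Let $\|\cdot\|_{-k}$ be the norm dual to $C^k(\mathbb S)$, and set
$$e_k(t)=\|\Psi(t)\|_{-k}+N^{-1}\|\partial_t\Psi(t)\|_{-k}.$$

*Step 3: initial data.* As $t\to0$, the map $Y\mapsto t^{-1}\mathsf A(\operatorname{Exp}tY)$ converges in $C^\infty(\mathbb S)$ to the orthogonal projection onto $\mathfrak a$. Fix a small $t_0>0$. Then the phases $\langle\hat\nu,\mathsf A(\operatorname{Exp}t_0Y)\rangle$, with $\hat\nu$ a unit vector, form a compact family of Morse functions on $\mathbb S$.

Insert the integral formula for $\varphi_\lambda$, and apply stationary phase on $\mathbb S$ for each $k\in K$. For some $k_0$ this gives $e_{k_0}(t_0)\lesssim N^{-(n-1)/2}$.

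*Step 4: propagation.* Duhamel's formula for (4.2) gives, for $k\ge k_0$,
$$e_{k+2}(t)\lesssim N^{-(n-1)/2}+N^{-1}t^a\int_{t_0}^t\|\Psi(s)\|_{-k}\,ds .$$
Since $|\varphi_\lambda|\le1$, we have the trivial bound $\|\Psi(s)\|_{-k_0}\lesssim s^ae^{|\rho|s}$. Starting from it and iterating $n$ times,
$$e_{k_0+2n}(t)\lesssim t^a\big(N^{-(n-1)/2}+N^{-n}e^{|\rho|t}\big).$$

Now $\widehat s_t(\lambda)$ is the pairing of $\Psi(t)$ with the function
$$Y\longmapsto t^{-(n-1)/2}J(tY)^{1/2}\Big/\int_{\mathbb S}J(tY')\,dY'.$$
By §2.4 the denominator is $\gtrsim t^{-a}e^{2|\rho|t}$. So this function and its $t$-derivative have $C^{k_0+2n}$ norm $O(t^ae^{-|\rho|t})$. Thus
$$\Phi(t)\lesssim t^a\big(e^{-|\rho|t}N^{-(n-1)/2}+N^{-n}\big).$$
Combine this with (4.1), using $\min(x+y,z)\le x+\sqrt{yz}$. ∎

## 5. Local smoothing in an action

Guth, Wang and Zhang [GWZ] proved that, for every $\epsilon>0$,
$$\|e^{i\varrho\sqrt{-\Delta}}F\|_{L^4(\mathbb R^2\times[1,2])}\lesssim\|F\|_{W^{\epsilon,4}}.$$
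Let $A^l_\varrho F(z)=\int_0^{2\pi}F(z+\varrho e^{i\theta})e^{il\theta}\,d\theta$. This operator is a sum of two half-wave operators with symbols of order $-1/2$, whose seminorms grow polynomially in $l$. The standard consequence is
$$\|A_\varrho^lF\|_{L^4(\mathbb R^2\times[1,2])}\lesssim(1+|l|)^C\|F\|_{W^{-3/8,4}}.\tag{5.1}$$
By scaling, $[1,2]$ may be replaced by $[e^{-CR},e^{CR}]$ at the cost of a factor $e^{C'R}$.

**Lemma 4.** *Let $\mathfrak g=\mathfrak{sl}_2(\mathbb R)$ and $t_0>0$. In every probability-preserving action, ergodic or not, and for $j,R\ge1$,*
$$\int_{t_0}^R\|\pi(s_t*Q_j)f\|_4^4\,dt\lesssim e^{CR}\,2^{-3j/2}\,\|f\|_4^4 .$$

*Proof.* Rescale the metric so that $G/K$ is the upper half-plane of curvature $-1$, with $o=i$. For $h\in L^4(G/K)$, let $F=\phi\cdot(h*Q_j)$. Here $\phi$ is a cutoff with bounded hyperbolic gradient that equals $1$ on $B(o,R+1)$ and is supported in $B(o,R+2)$. On that ball the Euclidean and hyperbolic metrics agree up to factors $e^{CR}$.

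The kernel $Q_j$ has mean zero, bounded $L^1$ norm, and support of radius $O(2^{-j})$. Hence $\|v*Q_j\|_{4/3}\lesssim2^{-j}\|\nabla v\|_{4/3}$ for test functions $v$. By duality,
$$\|F\|_{W^{-1,4}(\mathbb R^2)}\lesssim e^{CR}2^{-j}\|h\|_4 .$$
Also $\|F\|_{L^4(\mathbb R^2)}\lesssim e^{CR}\|h\|_4$. Interpolation gives $\|F\|_{W^{-3/8,4}}\lesssim e^{CR}2^{-3j/8}\|h\|_4$.

The hyperbolic circle with centre $x+iy$ and radius $t$ is the Euclidean circle with centre $z=x+iy\cosh t$ and radius $\varrho=y\sinh t$. Its normalized hyperbolic arclength is
$$\frac{d\theta}{2\pi(\cosh t+\sinh t\sin\theta)},$$
whose $l$-th Fourier coefficient has modulus $\tanh(t/2)^{|l|}$. So for $x+iy\in B(o,1)$ and $t\le R$,
$$|h*Q_j*s_t(x+iy)|\lesssim\sum_l\tanh(R/2)^{|l|}\,|A^l_\varrho F(z)| .$$
The map $(x,y,t)\mapsto(z,\varrho)$ is injective, with Jacobian $y\asymp1$. Also $\sum_l(1+|l|)^C\tanh(R/2)^{|l|}\lesssim e^{C'R}$. Thus (5.1) gives
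$$\int_{t_0}^R\int_{B(o,1)}|h*Q_j*s_t|^4\,d\mathrm{vol}\,dt\lesssim e^{CR}2^{-3j/2}\|h\|_4^4 .$$

For each point $x\in X$, apply this to $h(gK)=(\pi(m_K)f)(g^{-1}x)$, truncated to $B(o,R+C)$, and integrate over $X$. This is Calderón's transference argument. It costs only the factor $\operatorname{vol}B(o,R+C)\lesssim e^{CR}$. ∎

## 6. Proof of Theorem A: sufficiency

For integers $R\ge1$ and $j\ge0$, let
$$\mathcal M_{R,j}f=\sup_{R\le t\le R+1}|\pi(s_t*Q_j)f|.$$
We write $\|\mathcal M\|_p$ for operator norms on $L^p$. Lemma 1(a) gives $\|\mathcal M_{R,j}\|_1\lesssim2^j$ and $\|\mathcal M_{R,j}\|_\infty\lesssim1$.

**High frequencies.** Let $j\ge1$. Apply Lemma 1(b) on $2^j$ intervals of length $2^{-j}$ and sum the squares. Then use Proposition 3 and (2.3), separately for $\mu\ge1$ and $\mu\le1$. Since $\mu^Me^{-\kappa\mu R}\lesssim R^{-M}$, we obtain for $M\ge n$
$$\|\mathcal M_{R,j}\|_2\lesssim2^{-j(n-2)/2}\big(e^{-\kappa R}+2^{-j}R^{a-M}\big).\tag{6.1}$$

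Suppose $n\ge3$ and $p>n/(n-1)$. Interpolating (6.1) with the $L^1$ or $L^\infty$ bound gives
$$\|\mathcal M_{R,j}\|_p\lesssim2^{-\epsilon j}R^{\theta(a-M)},$$
with $\epsilon,\theta>0$ independent of $M$. For $p\le2$ one has $\epsilon=n-1-n/p$. For large $M$ this bound is summable in $R$ and $j$.

Suppose $n=2$ and $p>2$. Interpolating (6.1) with $L^\infty$ gives
$$\|\mathcal M_{R,j}\|_p\lesssim e^{-\kappa R}+(2^{-j}R^{a-M})^{2/p}.$$
Lemma 4 and Lemma 1(c) give $\|\mathcal M_{R,j}\|_4\lesssim e^{CR}2^{-j/16}$. Interpolating this with $L^2$ or $L^\infty$ gives
$$\|\mathcal M_{R,j}\|_p\lesssim e^{CR}2^{-\epsilon j}.$$
Combine the two displayed bounds using $\min(x+y,z)\le x^{1-\theta}z^\theta+y$, with $\theta>0$ small. The result is
$$\|\mathcal M_{R,j}\|_p\lesssim e^{-\kappa'R}2^{-\epsilon'j}+(2^{-j}R^{a-M})^{2/p},$$
which is again summable for large $M$.

**Low frequencies.** By (2.4) and (2.5), $|s_t*Q_0|$ is at most a constant times the normalized measure of the ball of radius $t+C$. Ball averages are good in $L^p$ for all $p>1$ [MNS]. This completes the proof of the maximal inequality.

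**Convergence.** Let $f$ be continuous with mean zero, and put $F(t)=\pi(s_t)f(x)$. By (2.4) and the compactness of $X$, the function $F$ is uniformly continuous on $[1,\infty)$.

For almost every $x$, the ball theorem and (2.4) give
$$\int_0^tF(s)|S_s|\,ds=o(|S_t|).$$
So for each fixed $\epsilon>0$, the mean of $F$ over $[t,t+\epsilon]$ with weight $|S_s|$ tends to $0$. Uniform continuity now gives $F(t)\to0$.

**Rate.** With a spectral gap, the second term of (6.1) can be omitted. The estimate then also holds for $j=0$, applied to $f-\int f$. All the interpolated bounds decay exponentially in $R$, and summing them gives (1.1). ∎

## 7. Proof of Theorem B: sufficiency

In this section $G$ is simple.

### 7.1. Counting roots

**Lemma 5.** *For nonempty $I$ we have $d(I)\ge|I|$. The inequality is strict unless $\mathfrak g\cong\mathfrak{sl}_{r+1}(\mathbb R)$. For that algebra $d(\{1\})=1$.*

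*Proof.* Fix $\nu\ne0$, and let $V$ be the span of the roots that do not vanish on $\nu$. Suppose a root $\beta$ vanishes on $\nu$ and is not orthogonal to some root $\gamma$ with $\gamma(\nu)\neq0$. Then $\gamma$ and $s_\beta\gamma$ lie in $V$, so $\beta\in V$. Thus all roots lie in $V\cup V^\perp$, and irreducibility gives $V=\mathfrak a^*$. Restricting to $\mathfrak a_I$ gives $d(I)\ge|I|$.

Suppose equality holds, with minimizer $\nu$. Then the roots counted by $d(I)$ have multiplicity one and restrict to a basis of $\mathfrak a_I^*$. Choose one of them, $\beta$, and a nonzero $H\in\mathfrak a_I$ killed by the others. Then:

$(*)$ The only roots that are nonzero on both $H$ and $\nu$ are $\pm\beta$.

In particular, no other root is proportional to $\beta$, and the roots in any plane containing $\beta$ lie on at most three lines. If there were roots of another length, they would span $\mathfrak a^*$. One of them would then generate with $\beta$ a system $B_2$ or $G_2$, which has too many lines. So the root system is simply laced, and all multiplicities equal one.

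Normalize $|\beta|^2=2$, and let $h$ be the Coxeter number. The roots $\gamma$ with $\langle\gamma,\beta\rangle=1$ form $h-2$ pairs $\{\gamma,\beta-\gamma\}$. By $(*)$, exactly one member of each pair satisfies $\gamma(\nu)=0$ and $\gamma(H)=\beta(H)$. Let $\gamma\ne\gamma'$ be two such members.

- If $\langle\gamma,\gamma'\rangle=-1$, then $\gamma+\gamma'$ is a root whose inner product with $\beta$ is $2$. So it equals $\beta$, contradicting $\beta(\nu)\ne0$.
- If $\langle\gamma,\gamma'\rangle=0$, then $\beta-\gamma-\gamma'=s_\gamma s_{\gamma'}\beta$ is a root with values $-\beta(H)$ and $\beta(\nu)$. This contradicts $(*)$.

Hence these $h-2$ roots and $\beta$ have pairwise inner products $1$, so they are linearly independent. Thus $h\le r+1$, which among simply laced systems forces type $A_r$. Type $A_r$ with multiplicity one is $\mathfrak{sl}_{r+1}(\mathbb R)$.

Finally, in type $A_r$ take $\nu$ to be the traceless part of $e_2$. Among the roots $e_1-e_l$, only $e_1-e_2$ is nonzero on $\nu$. So $d(\{1\})=1$. ∎

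This proves the statements about the value of $p_G$ in (1) and (2). If $r=1$, then $q=n-1$ and Theorem B follows from Theorem A. From now on $r\ge2$. We apply all operators to $f-\int f$, so that (2.1) is available.

### 7.2. Boxes, and the case $q>1$

For $N\ge1$ and $H\in\mathfrak a^+$, put
$$V_N(H)=\prod_i\max\big(1,\ N\min(1,\alpha_i(H))\big)=\exp\int_{1/N}^1|I_H(\tau)|\,\frac{d\tau}\tau .$$

Write $\nu=w'\sum x_i\omega_i$ with $w'\in W$ and $x_i\ge0$. Let $\nu_0=w'\omega_i$, where $x_i$ is the largest coefficient. Then $\beta(\nu_0)\ne0$ implies $|\langle\nu,\beta^\vee\rangle|\ge c|\nu|$. So, when $c|\nu|\ge1$,
$$d_{\nu,c|\nu|}(I)\ge d(I)\ge q|I|.$$

Let $N=2^j$. Apply Proposition 2 with $L=\max(1,c|\nu|)$, and then (2.1) and (2.3). Replacing $N_\lambda$ by $N$ costs a fixed power of their ratio, which (2.3) absorbs when $M$ is large. We obtain
$$|\widehat Q_j(\lambda)|\,|\nabla^ku(H)|\lesssim e^{-\kappa|H|}\,N^k\,V_N(H)^{-q/2}\qquad(0\le k\le r).\tag{7.1}$$

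Divide each coordinate axis $\alpha_i\ge0$ into the intervals
$$[0,2^{-j}],\qquad[2^{-l-1},2^{-l}]\quad(0\le l<j),\qquad[l,l+1]\quad(l\ge1).$$
Call their products *boxes*. For a box $B$, let $H_B$ be its lowest corner, and put
$$V_B=V_N(H_B),\qquad\mathcal M_Bf=\sup_{H\in B}|\pi(\sigma_H*Q_j)f|.$$
The box consists of $V_B$ coordinate cubes of side $1/N$, and $V_N\ge V_B$ on $B$.

At most $C(R+j)^r$ boxes meet the shell $R\le|H|\le R+1$, where $R\ge1$. Each of them has $V_B\gtrsim N$. For these boxes, Lemma 1 and (7.1) give
$$\|\mathcal M_B\|_1\lesssim V_B,\qquad\|\mathcal M_B\|_2\lesssim e^{-\kappa R}V_B^{(1-q)/2},\qquad\|\mathcal M_B\|_\infty\lesssim1.\tag{7.2}$$

Suppose $q>1$. For $1<p\le2$, interpolation gives the exponent $1/p-q(1-1/p)$ for $V_B$, which is negative exactly when $p>p_G$. For $p>2$ we interpolate with $L^\infty$. So for every $p>p_G$,
$$\Big\|\sup_{R\le|H|\le R+1}|\pi(\sigma_H*Q_j)f|\Big\|_p\lesssim e^{-\kappa R}\,2^{-\epsilon j}\,\|f\|_p .\tag{7.3}$$
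Summing over $j$ and $R$ gives (1.1), which implies both the maximal inequality and convergence.

For the ray in (3), we have $I_{tH_0}(\tau)=I$ for all $t\ge1$ and all small $\tau$. So on the ray, (7.1) holds with $N^{-d(I)/2}$ in place of $V_N^{-q/2}$. On each unit segment the $L^1$ bound is $N$ and the $L^2$ bound is $e^{-\kappa R}N^{(1-d(I))/2}$. Interpolation proves (3) when $d(I)\ge2$. When $d(I)=1$, statement (3) follows from the result for the whole family, which we now complete.

### 7.3. The critical case $\mathfrak{sl}_{r+1}(\mathbb R)$

Here $q=1$, and we must prove (7.3) for $p>2$. By (7.2) we may assume that $j$ is large. Put
$$\epsilon_1=\frac1{32r},\qquad L=N^{1-\epsilon_1}.$$
We treat separately the boxes that are far from the edges $\mathbb R_+\omega_i$ of the chamber and those that are near an edge.

**Boxes far from the edges.** Suppose $B$ meets the shell and $\alpha_i(H_B)\ge1/L$ for two indices $i=i_1,i_2$. We claim that
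$$\|\mathcal M_B\|_2\lesssim e^{-\kappa R}N^{-\epsilon_1/2}.\tag{7.4}$$

Use coordinates in which the numbers $\langle\nu,\beta^\vee\rangle$ are the differences $\nu_k-\nu_l$. Sort the coordinates of $\nu$ and cut the list into blocks at every gap of size at least $L$. We split the spectrum into finitely many Borel sets according to the following two cases.

*Case 1: there are at least three blocks, or two blocks each of size at least two.* The roots joining different blocks form a graph that remains connected after any one edge is deleted. So these roots span $\mathfrak a^*$ even after one pair $\pm\beta$ is removed. The same holds for their $W$-translates. Hence $d_{\nu,L}(I)\ge|I|+1$ for $I\ne\emptyset$.

For $H\in B$, the set $I_H(\tau)$ is nonempty when $\tau<c$. So the square of the last factor in Proposition 2 is
$$\lesssim V_L(H)^{-1}L^{-1}\le V_B^{-1}(N/L)^rL^{-1}\le V_B^{-1}N^{-1/2}.$$
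The argument for (7.2) now gives the bound $e^{-\kappa R}N^{-1/4}$ on this part of the spectrum.

*Case 2: all other $\nu$.* Then $\nu$ lies within $O(L)$ of a line $\mathbb R\bar e_l$, where $\bar e_l$ is the traceless part of a coordinate vector. Fix $l$, and treat each half-wave $u_w$ separately. Choose a unit vector $\xi$ in the plane $\operatorname{span}(\omega_{i_1},\omega_{i_2})$ with $\langle\bar e_l,w\xi\rangle=0$. Then $|(\lambda+\rho)(w\xi)|\lesssim L$.

Let $B^*$ be the enlargement of $B$ by distance $c/L$ in the directions of this plane. On $B^*$ we still have $V_N\gtrsim V_B$. Every root with $\beta(w\xi)\neq0$ satisfies $|\beta(wH)|\gtrsim1/L$ for $H\in B^*$. Thus (3.1) gives
$$|\partial_\xi u_w(H+Z)|\lesssim L\,|u(H+Z)|\qquad\big(H\in B^*,\ |Z|\le c/\max(N,N_\lambda)\big).$$
Cauchy's estimates then give, in addition to (7.1),
$$|\widehat Q_j(\lambda)|\,|\nabla^k\partial_\xi u_w(H)|\lesssim e^{-\kappa R}\,L\,N^k\,V_B^{-1/2}\qquad(H\in B^*,\ k\le r).$$

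Cover $B$ by $O(V_BL/N)$ parallelepipeds contained in $B^*$. Each has one edge of length $\asymp1/L$ along $\xi$, and its other edges have length $\asymp1/N$. By Lemma 1(b), the maximal operator of the multiplier $\widehat Q_j\,u_w(H)$ over one parallelepiped has $L^2$ norm $O(e^{-\kappa R}V_B^{-1/2})$. Summing squares gives $e^{-\kappa R}(L/N)^{1/2}$. This proves (7.4).

Interpolating (7.4) with $L^\infty$ and summing over the boxes gives (7.3) for this part of the shell.

**Near an edge.** The rest of the shell is covered by the sets
$$\Omega_i=\{H\in\mathfrak a^+:\ R\le|H|\le R+1,\ \alpha_l(H)\le2/L\text{ for }l\ne i\}.$$
Let $\mathcal M$ be the maximal operator over one of them. By (7.2),
$$\|\mathcal M\|_2\lesssim e^{-\kappa R}j^r,\qquad\|\mathcal M\|_\infty\lesssim1.\tag{7.5}$$

Write $\alpha=\alpha_i$. The $1/N$-neighbourhood of $\Omega_i$ is covered by the segments
$$H(t)=H'+t\omega_i,\qquad\alpha(H')=0,\quad|H'|\lesssim1/L,\quad t_0\le t\le CR,$$
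for some fixed $t_0>0$. We claim that on each segment
$$\int_{t_0}^{CR}\|\pi(\sigma_{H(t)}*Q_j)f\|_4^4\,dt\lesssim e^{C'R}N^{-9/8}\|f\|_4^4.\tag{7.6}$$

Let $G_\alpha$ be the connected subgroup with Lie algebra $\mathfrak{sl}_2(\mathbb R)$ attached to $\alpha$, and let $H_\alpha=\alpha/|\alpha|^2$. Denote by $s^\alpha_t$ the average over the double coset of $\exp(tH_\alpha)$ under $G_\alpha\cap K$. Denote by $P^\alpha_k$ and $Q^\alpha_k$ the kernels of §2.3 for $G_\alpha$.

Write $H(t)=Z(t)+tH_\alpha$. Then $\alpha(Z(t))=0$, so $\exp Z(t)$ commutes with $G_\alpha$. Hence
$$\sigma_{H(t)}=m_K*\delta_{\exp Z(t)}*s_t^\alpha*m_K .$$
Choose $k$ with $2^k\asymp N^{3/4}$, and split
$$s_t^\alpha=s_t^\alpha*P_k^\alpha+\sum_{l>k}s_t^\alpha*Q_l^\alpha .$$

For the sum, note that $\pi(m_K*\delta_{\exp Z(t)})$ is a contraction on $L^4$. Apply Lemma 4 to the $G_\alpha$-action and the function $\pi(Q_j)f$. The sum contributes to (7.6) at most a constant times
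$$e^{C'R}2^{-3k/2}\|f\|_4^4\asymp e^{C'R}N^{-9/8}\|f\|_4^4 .$$

For the first term, (2.5) applied to $G_\alpha$ shows that
$$s_t^\alpha*P_k^\alpha=\int s^\alpha_{t+\tau}\,g_t(\tau)\,d\tau,\qquad|g_t(\tau)|\lesssim2^k\,\mathbf 1_{|\tau|\le C2^{-k}}.$$
So this term produces the operator
$$T_t=\int\pi\big(\sigma_{H(t)+\tau H_\alpha}*Q_j\big)\,g_t(\tau)\,d\tau,$$
which has norm $O(1)$ on $L^\infty$.

To bound $T_t$ on $L^2$, let $\alpha'$ be a simple root adjacent to $\alpha$. At $H=H(t)+\tau H_\alpha$ we have $\alpha'(H)=\alpha'(H')-\tau/2$. Since $H$ is close to $t\omega_i$, its dominant representative is $H^+=wH$ for some $w$ fixing $\omega_i$. Then $\alpha_i(H^+)\gtrsim1$. The root $w\alpha'$ is a combination of the $\alpha_l$ with $l\ne i$, so $\max_{l\ne i}\alpha_l(H^+)\gtrsim|\alpha'(H)|$. Thus
$$V_N(H^+)\gtrsim N\big(1+N|\alpha'(H')-\tau/2|\big).$$
By (7.1),
$$\|T_t\|_2\lesssim2^kN^{-1/2}\int_{|\tau|\le C2^{-k}}\big(1+N|\alpha'(H')-\tau/2|\big)^{-1/2}d\tau\lesssim\frac{2^{k/2}}N\asymp N^{-5/8}.$$
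Interpolation gives $\|T_t\|_4^4\lesssim N^{-5/4}$. This proves (7.6).

The parameters $H'$ fill a set of measure $O(L^{1-r})$. So Lemma 1(c) with $\epsilon=\epsilon_1$ gives
$$\|\mathcal M\|_4^4\lesssim e^{CR}\big(N^{r+\epsilon_1}L^{1-r}N^{-9/8}+N^{-1}\big)\lesssim e^{CR}N^{-3/32}.$$

For $2<p<\infty$, interpolating this bound and (7.5) gives both
$$\|\mathcal M\|_p\lesssim e^{CR}2^{-\epsilon j}\qquad\text{and}\qquad\|\mathcal M\|_p\lesssim e^{-\kappa R}j^r.$$
A geometric mean, with small weight on the first bound, gives (7.3) for $\Omega_i$. This completes the proof of sufficiency in Theorem B, and of (1.1). ∎

## 8. Sharpness

Since $X$ is a probability space, it is enough to give counterexamples at the endpoints.

**Theorem A at $p=n/(n-1)$.** We use Stein's classical example. Let $\Gamma$ be a torsion-free cocompact lattice in $\operatorname{Ad}G$, and let $X=\operatorname{Ad}G/\Gamma$. The $K$-invariant functions on $X$ are the functions on the closed manifold $\Gamma\backslash G/K$.

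Fix a point $y_0$ of this manifold. Put
$$f(y)=\frac{d(y,y_0)^{1-n}}{\log(1/d(y,y_0))}$$
near $y_0$, and $f=0$ elsewhere. Then $f\in L^{n/(n-1)}$. Its lift to $G/K$ has infinite integral over every sphere passing through a lift of $y_0$. About any centre there are such spheres of arbitrarily large radius. So $\limsup_{t\to\infty}\pi(s_t)f=\infty$ everywhere.

**Theorem B(1) at $p=2$.** Let $X$ be the space of unimodular lattices in $\mathbb R^{r+1}$. The group $G$ acts on it through $\operatorname{Ad}G=PSL_{r+1}(\mathbb R)$.

Let $\phi(s)=|s|^{-1/2}/\log(1/|s|)$ for $0<|s|<\frac12$, and $\phi(s)=0$ otherwise. Define the $K$-invariant function
$$f(\Lambda)=\max_{v\in\Lambda\setminus0}\phi(|v|^2-1).$$
By Siegel's mean value formula,
$$\int_Xf^2\le\int_{\mathbb R^{r+1}}\phi(|v|^2-1)^2\,dv<\infty .$$

Take any lattice $\Lambda$ and any $v\in\Lambda$ with $|v|=e^t>1$. Let $g_t=\operatorname{diag}(e^{rt},e^{-t},\dots,e^{-t})$. For $k\in SO(r+1)$ and $y=kv/|v|$,
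$$|g_tkv|^2-1=(e^{2(r+1)t}-1)\,y_1^2 .$$
If $\exp(-H)=g_t$, it follows that
$$\pi(\sigma_H)f(\Lambda)\ge\int_{S^r}\phi\big((e^{2(r+1)t}-1)y_1^2\big)\,dy=\infty .$$
The vector $v$ can be arbitrarily long, so $\limsup_{H\to\infty}\pi(\sigma_H)f(\Lambda)=\infty$ for every $\Lambda$.

This completes the proofs of Theorems A and B. ∎
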